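\documentclass[12pt]{article}
\usepackage{a4}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{cite}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\begin{document}
\title{Last planar case of the Total Coloring Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
According to the Total Coloring Conjecture, $\Delta+2$ colors suffice to color the vertices and edges of any graph with maximum degree $\Delta$ so that adjacent or incident elements get distinct colors. Since 1999, the conjecture has been known to hold for planar graphs for every value of $\Delta$ except $\Delta=6$. We settle this remaining case. More generally, we show that eight colors suffice for every $4$-colorable graph with maximum degree six.
\end{abstract}

\section{Introduction}

The Total Coloring Conjecture, posed independently by Behzad~\cite{behzad} and Vizing~\cite{vizing68} in the 1960's, is among the central open problems of graph coloring. A {\em total coloring} of a graph assigns colors to its vertices and edges so that any two adjacent vertices, any two adjacent edges, and any edge and its end get distinct colors. The conjecture states that every simple graph with maximum degree $\Delta$ has a total coloring with at most $\Delta+2$ colors. It is known to be true for $\Delta\le 5$~\cite{rosenfeld,vijayaditya,kostochka77,kostochka96}, and Molloy and Reed~\cite{molloy} showed that $\Delta+10^{26}$ colors suffice when $\Delta$ is large. (A proof of the whole conjecture was announced in the preprint~\cite{murthy}, but the later literature treats even the planar case as open.)

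Planar graphs have received particular attention; see Table~\ref{tab-bounds}. Borodin~\cite{borodin} proved the conjecture for planar graphs with $\Delta\ge 9$, the case $\Delta=8$ can be found in~\cite{jensen}, and Sanders and Zhao~\cite{sanderszhao} proved the case $\Delta=7$ in 1999. For $\Delta=6$, the best bound valid for all planar graphs has been nine (see~\cite{basavaraju}). Eight colors were known to suffice under various restrictions on short cycles~\cite{sun,roussel,zhuxu}, and Zhu~\cite{zhu} has recently shown that they suffice for maximal planar graphs. The latter result does not cover all planar graphs, since triangulating a graph can increase its maximum degree.

\begin{table}
\begin{center}
\begin{tabular}{|l|c|c|c|c|c|c|c|}
\hline
Value of $\Delta$ & 3 & 4 & 5 & 6 & 7 & 8 & $\ge 9$ \\
\hline
Upper bound & 5 & 6 & 7 & {\bf 8} & 9 & 10 & $\Delta+2$ \\
Source & \cite{rosenfeld,vijayaditya} & \cite{kostochka77} & \cite{kostochka96} & {\bf here} & \cite{sanderszhao} & \cite{jensen} & \cite{borodin} \\
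\hline
\end{tabular}
\end{center}
\caption{The cases of the Total Coloring Conjecture for planar graphs.}
\label{tab-bounds}
\end{table}

We prove the missing case in a form that does not refer to planarity.

\begin{theorem}
\label{thm-main}
Every $4$-colorable graph with maximum degree at most six has a total coloring with at most eight colors.
\end{theorem}

\noindent Combining Theorem~\ref{thm-main} with the Four Color Theorem~\cite{appel,robertson} and the other results in Table~\ref{tab-bounds} gives the following.

\begin{corollary}
\label{cor-planar}
The Total Coloring Conjecture holds for all planar graphs.
\end{corollary}

Our proof bears some resemblance to the way in which Hebdige and Kr\'al'~\cite{hebdige} proved the case $\Delta^*=6$ of the Cyclic Coloring Conjecture. They complete a partial coloring greedily, having arranged that the elements colored last save a color, and they use discharging to show that a configuration where this is possible always occurs. We complete our coloring on the same principle; in particular, Lemma~\ref{lm-cycle} extends their list coloring lemma~\cite[Lemma~4]{hebdige}. However, our partial coloring comes from four extremal matchings instead of from a smaller graph. Accordingly, charge is sent to the components of a Gallai--Edmonds decomposition, and a theorem of Haxell~\cite{haxell} on independent transversals takes the place of Euler's formula. The proof of Theorem~\ref{thm-main} needs no computer assistance.

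Two related problems should be mentioned. The first is the conjecture of Vizing that planar graphs with maximum degree six are $6$-edge-colorable (see~\cite{jensen}). It would imply the planar case of Theorem~\ref{thm-main} by the following well-known argument~\cite{jensen,basavaraju}, on which our proof also builds. If a graph is $4$-colorable and $\Delta$-edge-colorable, then the edges of two color classes can be recolored with the four colors used on the vertices, which gives a total coloring with $\Delta+2$ colors. We do not resolve Vizing's conjecture. The second problem is the Total Coloring Conjecture for all $4$-colorable graphs, discussed in~\cite{basavaraju}. Theorem~\ref{thm-main} settles its smallest open case. It also extends Corollary~\ref{cor-planar} to all graphs with no $K_5$ minor: these graphs are $4$-colorable~\cite{wagner,appel}, and those with $\Delta\ge 7$ are $\Delta$-edge-colorable by a result of Feng, Gao and Wu~\cite{feng}.

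\section{Notation}

All graphs are finite and simple. The degree of a vertex $v$ in a graph $H$ is denoted by $d_H(v)$. An edge {\em leaves} a set of vertices, or a subgraph, if exactly one of its ends lies in it. A matching {\em covers} the ends of its edges and {\em misses} all other vertices. By switching along augmenting paths, any matching can be turned into a maximum matching that covers all the vertices covered originally.

A graph $K$ is {\em factor-critical} if $K-v$ has a perfect matching for every vertex $v$. Such a graph is connected and has an odd number of vertices, and it is not bipartite unless it is a single vertex. A {\em balloon} is a factor-critical graph in which one vertex, the {\em root}, has degree two and all other vertices have degree three. We need the following part of the Gallai--Edmonds Structure Theorem~\cite[Theorem~3.2.1]{lovasz}.

\begin{theorem}
\label{thm-GE}
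Let $H$ be a graph, let $D$ be the set of vertices missed by at least one maximum matching of $H$, let $A$ be the set of vertices outside $D$ with a neighbor in $D$, and let $C=V(H)\setminus(A\cup D)$. Then $H[C]$ has a perfect matching and every component $K$ of $H[D]$ is factor-critical. Moreover, every maximum matching of $H$ contains a matching of $K$ that covers all but one of the vertices of $K$.
\end{theorem}

Let $G$ be a $6$-regular graph. A {\em packing} in $G$ is a quadruple $(M_1,\ldots,M_4)$ of pairwise edge-disjoint matchings such that each vertex is missed by at most one of them. We write $X_i$ for the set of vertices missed by $M_i$; these vertices are {\em exposed} and have {\em type} $i$. An edge contained in none of the four matchings is {\em free}. Each exposed vertex is incident with exactly three free edges, and each other vertex with exactly two. A {\em cluster} is a component of the graph formed by the exposed vertices and the free edges between them.

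The spanning subgraph of $G$ formed by $M_i$ and the free edges is denoted by $H_i$. The exposed vertices of types other than $i$ have degree four in $H_i$, and all remaining vertices have degree three. Suppose that a balloon $B$ is an induced subgraph of $H_4$ and contains no vertex of type $1$, $2$ or $3$. Then exactly one edge of $H_4$ leaves $B$, and it is incident with the root. If this edge is free, then $B$ is a {\em pendant balloon} of the packing.

\section{Overview of the proof}
\label{sec-overview}

It is enough to prove Theorem~\ref{thm-main} for $6$-regular graphs. Indeed, given a $4$-colored graph with maximum degree at most six that is not $6$-regular, take two copies of it, shift the colors cyclically in the second copy, and join each vertex of degree less than six to its twin. The new graph is properly $4$-colored and has larger minimum degree. After at most six such steps, we get a $6$-regular $4$-colorable supergraph of the original graph. From now on, $G$ is a fixed $6$-regular $4$-colorable graph.

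The graph $G$ has a packing. By Petersen's theorem~\cite{petersen}, $G$ has a $2$-factor, and by Vizing's theorem~\cite{vizing64}, the $4$-regular graph obtained by removing its edges is $5$-edge-colorable. Any four of the five color classes form a packing. A packing is {\em minimal} if it has the smallest possible number of exposed vertices, and it is {\em optimal} if it maximizes $|X_4|$ among the minimal packings.

We would like to give the color $i$ to the edges of $M_i$ and the vertices of $X_i$, and to color the remaining vertices properly with the colors $5,\ldots,8$. The free edges could then be colored with $5,\ldots,8$ by a list coloring argument. The obstacle is that the sets $X_i$ need not be independent. We call a packing {\em good} if
\begin{itemize}
\item the sets $X_1$, $X_2$ and $X_3$ are independent in $G$, and
\item there is a (possibly empty) family of vertex-disjoint pendant balloons such that the vertices of $X_4$ outside these balloons form an independent set in $G$.
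\end{itemize}
In Section~\ref{sec-reduc}, we exclude some configurations from optimal packings, and we show that a good packing yields a total coloring with eight colors. In Section~\ref{sec-rules}, we turn an optimal packing into a good one by replacing its matchings one at a time. The discharging argument given there shows that there is always enough freedom in choosing the vertices missed by the new matching.

\section{Reducible configurations}
\label{sec-reduc}

The configurations treated in this section are of two kinds: those that allow us to improve a packing, and those to which a partial coloring can always be extended.

\subsection{Simple switching reductions}

The first lemma is a Kempe chain argument. It is analogous to the lemma on color orbits used by Sanders and Steurer~\cite{steurer} for edge coloring multigraphs.

\begin{lemma}
\label{lm-cluster}
In a minimal packing, no two vertices of the same cluster have the same type.
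\end{lemma}

\begin{proof}
Suppose otherwise. Among all minimal packings and all paths $v_0\cdots v_k$, $k\ge 1$, that lie in a cluster and have ends of the same type, choose a packing and a path with $k$ smallest. Let $i$ be the type of $v_0$ and $v_k$. If $k=1$, then adding $v_0v_1$ to $M_i$ gives a packing with fewer exposed vertices. Hence $k\ge 2$, and $v_1$ has a type $j\ne i$.

The component of $M_i\cup M_j$ containing $v_1$ is a path from $v_1$ to another vertex of type $i$ or $j$. Exchange $M_i$ and $M_j$ along this path. The result is a packing with the same free edges and the same exposed vertices, in which only the two ends of the path have changed their types. Now $v_1$ has type $i$, and so does at least one of $v_0$ and $v_k$. This contradicts the choice of $k$.
\end{proof}

\begin{lemma}
\label{lm-edge}
Let $ww'$ be an edge of $G$ whose ends both have type $i$ in an optimal packing. Then $ww'\in M_j$ for some $j\in\{1,2,3\}\setminus\{i\}$, and the cluster of $w$ contains no vertex of type $j$.
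\end{lemma}

\begin{proof}
The edge $ww'$ is not free by Lemma~\ref{lm-cluster}, so it belongs to $M_j$ for some $j\ne i$. Move it from $M_j$ to $M_i$. This gives a minimal packing with the same clusters, in which $w$ and $w'$ have type $j$ and all other types are unchanged. Since the original packing was optimal, $j\ne 4$. By Lemma~\ref{lm-cluster} applied to the new packing, no other vertex in the cluster of $w$ has type $j$.
\end{proof}

\subsection{List coloring argument}

We now turn to coloring the free edges. The case $n=3$ of the next lemma is~\cite[Lemma~4]{hebdige}, phrased in terms of edges.

\begin{lemma}
\label{lm-cycle}
Consider a graph consisting of a cycle with consecutive edges $e_1,\ldots,e_n$ and a pendant edge $f$ attached at the common vertex of $e_1$ and $e_n$. If $e_1$ and $e_n$ have lists of three colors and all other edges have lists of two colors, then the edges can be properly colored from their lists.
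\end{lemma}

\begin{proof}
Give $e_1$ a color that is not in the list of $f$, and then color $e_2,\ldots,e_n,f$ greedily in this order. Each of $e_2,\ldots,e_{n-1}$ has to avoid one color and $e_n$ has to avoid two. The edge $f$ has to avoid only the color of $e_n$.
\end{proof}

The following lemma could also be derived from the characterization of degree-choosable graphs~\cite{erdos}. Its case $W=V(F)$ is the recoloring argument mentioned in the introduction.

\begin{lemma}
\label{lm-list}
Let $F$ be a graph with maximum degree at most three, let $W$ be a set of vertices of degree at most two in $F$, and let $c$ be a proper coloring of $F[W]$ with the colors $5,\ldots,8$. Then the edges of $F$ can be properly colored with $5,\ldots,8$ so that no edge incident with a vertex $v\in W$ gets the color $c(v)$.
\end{lemma}

\begin{proof}
We may assume that $F$ is connected and has an edge. Set $b(v)=2$ for $v\in W$ and $b(v)=3$ otherwise. An edge $uv$ has a list of $b(u)+b(v)-2$ permitted colors, and it is adjacent to $d_F(u)+d_F(v)-2\le b(u)+b(v)-2$ edges. So it can be colored greedily whenever some adjacent edge is still uncolored. Consequently, for any non-empty set $S$ of edges, we can color all edges outside $S$ by taking them in the order of non-increasing distance from $S$ in the line graph. Afterwards, each edge of $S$ has at least as many available colors as it has adjacent edges in $S$.

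If $d_F(v)<b(v)$ for some vertex $v$, let $S$ consist of a single edge incident with $v$. This edge has more permitted colors than adjacent edges, so the coloring can be completed. Assume now that $d_F(v)=b(v)$ for all vertices $v$.

If $W=V(F)$, then $F$ is a cycle and all lists have size two. If two adjacent edges have different lists, give one of them a color missing from the list of the other, and proceed greedily around the cycle, ending with the other edge. If all lists are equal, then $c$ uses only two colors. The cycle is then even, and its edges can be colored alternately.

If $W\ne V(F)$, then $F$ has minimum degree at least two and is not a cycle. Take a shortest cycle of $F$. Since $F$ is connected, one of the vertices of this cycle is incident with a third edge $f$, and $f$ is not a chord. Let $S$ consist of $f$ and the edges of the cycle, and complete the coloring using Lemma~\ref{lm-cycle}.
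\end{proof}

\subsection{Special argument for balloons}

In a balloon, we do not need to use the color $4$ on any vertex, whatever color the edge leaving the balloon has received.

\begin{lemma}
\label{lm-balloon}
Let $B$ be a balloon with root $r$, let $c$ be a proper coloring of its vertices with the colors $5,\ldots,8$, and let $\beta\in\{5,\ldots,8\}\setminus\{c(r)\}$. Then $c$ extends to a total coloring of $B$ with the colors $4,\ldots,8$ in which no edge incident with $r$ has the color $\beta$.
\end{lemma}

\begin{proof}
Split the colors $5,\ldots,8$ into two pairs, one of which is $\{c(r),\beta\}$. For a vertex $v$, let $\bar c(v)$ be the color paired with $c(v)$, and call the two colors of the other pair {\em foreign} to $v$. An edge is {\em internal} if the colors of its ends belong to the same pair, and it is {\em crossing} otherwise. The crossing edges form a bipartite graph, so $B$ has an internal edge.

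Add a new vertex $r_0$ and the edge $r_0r$, and declare this edge to be crossing. The resulting graph is connected and has edges of both kinds. Hence some vertex $w$ of $B$ is incident with edges of both kinds. Give the color $4$ to the edges of a perfect matching of $B-w$. In the graph formed by the uncolored edges, $r_0$ has degree one, $w$ has degree three, and all other vertices have degree two. So one of its components consists of a path from $r_0$ to $w$ and a cycle meeting the path only in $w$, and its other components are cycles.

Direct the path towards $w$ and direct each cycle cyclically. By the choice of $w$, we can choose the direction of the cycle through $w$ so that the two edges directed into $w$ are of different kinds. Every vertex of $B$ now has exactly one outgoing edge, at most one incoming crossing edge and at most one incoming internal edge.

Give each directed crossing edge the color $\bar c(v)$, where $v$ is its head. In particular, $r_0r$ gets the color $\beta$, and the color of any other directed crossing edge is foreign to its tail. The directed internal edges form vertex-disjoint directed paths and cycles. The vertices of each of them are colored from a single pair, so the cycles are even. Color the edges of each of these paths and cycles alternately with the two colors foreign to its vertices. In the case of a path, the outgoing edge at its last vertex is crossing, and we choose the alternation so that the last edge of the path gets a different color from this edge.

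Consider a vertex $v$ of $B$. Its incoming crossing edge, if any, has the color $\bar c(v)$. Its outgoing edge and its incoming internal edge, if any, have distinct colors foreign to $v$. Its remaining edge, if any, has the color $4$. Hence the edges at $v$ have distinct colors different from $c(v)$, and removing $r_0$ gives the desired coloring.
\end{proof}

\begin{lemma}
\label{lm-good}
If $G$ has a good packing, then $G$ has a total coloring with eight colors.
\end{lemma}

\begin{proof}
Fix a family of pendant balloons as in the definition of a good packing, and a proper vertex coloring $c$ of $G$ with the colors $5,\ldots,8$. For $i\in\{1,2,3\}$, give the color $i$ to the edges of $M_i$ and the vertices of $X_i$. Give the color $4$ to the edges of $M_4$ and the vertices of $X_4$ that lie outside the balloons. Let $W$ be the set of the remaining vertices, which includes all vertices of the balloons, and color $W$ according to $c$. Since the packing is good, no two adjacent or incident elements have received the same color.

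Let $F$ be the spanning subgraph formed by the free edges that are not edges of the balloons. Its maximum degree is at most three. A vertex of $W$ outside the balloons is not exposed and so has degree two in $F$, and a vertex of a balloon has degree at most one in $F$. Hence we can color the edges of $F$ by Lemma~\ref{lm-list}.

Only the edges of the balloons remain uncolored. The colored edges incident with a balloon $B$ have the colors $1$, $2$ and $3$, except for the free edge leaving $B$ at its root $r$, which has a color $\beta\in\{5,\ldots,8\}\setminus\{c(r)\}$. We finish by applying Lemma~\ref{lm-balloon} to each balloon.
\end{proof}

\section{Discharging rules}
\label{sec-rules}

Fix an optimal packing and an index $i\in\{1,2,3,4\}$. Let $H=H_i$, let $Z$ be the union of the sets $X_j$ with $j\ne i$, and let $U=V(G)\setminus Z$. Recall that the vertices of $Z$ have degree four in $H$ and those of $U$ have degree three.

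A matching is {\em admissible} if it is a maximum matching of $H$ and it covers $Z$. The matching $M_i$ is admissible: it covers $Z$, and an augmenting path in $H$ would give a packing with fewer exposed vertices. Replacing $M_i$ with any admissible matching gives a packing with the same sets $X_j$, $j\ne i$, and the same value of $|X_i|$. So the new packing is optimal, too.

An edge of $G$ is a {\em conflict} if some admissible matching misses both of its ends. The reductions from the previous section limit the number of conflicts at a vertex.

\begin{lemma}
\label{lm-conflict}
The following holds for every vertex $w\in U$.
\begin{itemize}
\item[(a)] If $i\ne 4$, or if $w$ is adjacent in $H$ to a vertex of $Z$, then $w$ is incident with at most two conflicts.
\item[(b)] If $w$ is adjacent in $H$ to three vertices of $Z$, or to two vertices of a triangle of $H[Z]$, then $w$ is incident with no conflict.
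\end{itemize}
\end{lemma}

\begin{proof}
Let $ww'$ be a conflict, and consider the optimal packing in which $M_i$ is replaced with an admissible matching $M$ missing $w$ and $w'$. In this packing, all edges of $H$ at $w$ are free, so the cluster of $w$ contains all vertices of $Z$ adjacent to $w$ in $H$. By Lemma~\ref{lm-edge}, $ww'$ is the edge of $M_j$ at $w$ for some $j\in\{1,2,3\}\setminus\{i\}$ such that this cluster is disjoint from $X_j$. Note that $M_j$ and $X_j$ do not depend on $M$.

If $i\ne 4$, there are only two possible values of $j$. If $w$ is adjacent in $H$ to a vertex of $X_k$, $k\ne i$, then $j\notin\{i,k\}$, which again leaves at most two values. This proves (a).

Under the assumption of (b), the cluster of $w$ contains three vertices of $Z$. In the case of a triangle, this is because $M$ contains at most one of the two edges of the triangle at its third vertex. By Lemma~\ref{lm-cluster}, these three vertices have all three types other than $i$, and so no value of $j$ is possible.
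\end{proof}

Let $D$, $A$ and $C$ be the sets from Theorem~\ref{thm-GE} for the graph $H$. We refer to the components of $H[D]$ as {\em pieces}. Every edge of $H$ leaving a piece has its other end in $A$. Each piece $K$ starts with no charge and receives charge according to the following three rules.
\begin{itemize}
\item[\bf R1] Each edge of $H$ joining $K$ to a vertex $a\in A$ sends $1/d_H(a)$ to $K$.
\item[\bf R2] Each vertex of $V(K)\cap U$ incident with one or two conflicts sends $1/4$ to $K$.
\item[\bf R3] Each vertex of $V(K)\cap U$ incident with no conflict sends $1$ to $K$.
\end{itemize}
A piece is {\em exceptional} if $i=4$, the piece contains no vertex of $Z$, and exactly one edge of $H$ leaves it. Since pieces are factor-critical, every exceptional piece is a balloon.

\begin{lemma}
\label{lm-charge}
Every piece that is not exceptional receives at least one unit of charge.
\end{lemma}

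\begin{proof}
Suppose that a piece $K$ is not exceptional and receives less than one unit. Let $t$ be the number of edges of $H$ leaving $K$, and let $q$ be the number of vertices of $K$ to which R2 applies. Then R3 applies to no vertex of $K$, and
\[t+q\le 3.\]
In particular, R2 applies to every vertex of $V(K)\cap U$ that satisfies the assumption of Lemma~\ref{lm-conflict}(a), and no vertex of $V(K)\cap U$ satisfies the assumption of Lemma~\ref{lm-conflict}(b). Let $Y=V(K)\cap Z$ and $y=|Y|$. The degrees in $H$ of the vertices of $K$ sum to $3|V(K)|+y$, and $|V(K)|$ is odd. Hence $y+t$ is odd.

Suppose that $y=0$, so $t\in\{1,3\}$. If $t=1$, then $K$ has at least three vertices, and $i\ne 4$ as $K$ is not exceptional. This gives $q\ge 3$, which is impossible. If $t=3$, then $q=0$, and so no vertex of $K$ is adjacent in $H$ to a vertex of $Z$. Each of the three edges leaving $K$ then sends $1/3$, which is also impossible.

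So $y\ge 1$. Let $s$ be the number of edges of $H$ leaving $Y$. Each of them either leaves $K$ or ends at one of the $q$ vertices of $K$ to which R2 applies. If $y=1$, this gives $t+q\ge 4$; hence $y\ge 2$. Each of the $q$ vertices is adjacent in $H$ to at most two vertices of $Y$, and therefore
\begin{equation}
\label{eq-s}
s\le t+2q\le 6-t.
\end{equation}

We claim that $s\ge 6$. If $y\in\{2,3\}$, then $s\ge 4y-y(y-1)=6$. If $y\ge 4$, consider the graph formed by $Y$ and the free edges with both ends in $Y$. The vertices of $Y$ have only three possible types, so each component of this graph has at most three vertices by Lemma~\ref{lm-cluster}. In particular, there are at least two components. A component with $p\le 3$ vertices is left by at least $3p-p(p-1)\ge 3$ free edges, and all of them leave $Y$. Thus at least six free edges leave $Y$, and the claim follows.

By (\ref{eq-s}), we have $s=6$ and $t=0$, and so $y$ is odd. The number of free edges leaving $Y$ has the same parity as $3y$. If $y\ge 5$, this number is therefore at least seven, contrary to $s=6$. We conclude that $y=3$, and $s=6$ implies that $H[Y]$ is a triangle. The six edges leaving $Y$ end at no more than three vertices of $V(K)\cap U$. One of these vertices is adjacent to two vertices of the triangle and so satisfies the assumption of Lemma~\ref{lm-conflict}(b), a contradiction.
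\end{proof}

An {\em independent transversal} of disjoint sets of vertices of a graph is an independent set consisting of one vertex from each of them. The next lemma is a weighted form of the theorem of Haxell~\cite{haxell}. We include a proof, which follows the induction of Haxell and Szab\'o~\cite{haxellszabo}. The set of neighbors of a vertex $x$ is denoted by $N(x)$.

\begin{lemma}
\label{lm-transversal}
Let $\Gamma$ be a graph with non-negative weights on its vertices such that $N(x)\cup N(x')$ has total weight at most one for every edge $xx'$. Then any family of disjoint sets of vertices of $\Gamma$, each of total weight at least one, has an independent transversal.
\end{lemma}

\begin{proof}
We prove the following statement, for all such graphs $\Gamma$ and all disjoint (possibly empty) sets $V_1,\ldots,V_m$ of vertices, by induction on $m$. If $V_2,\ldots,V_m$ have an independent transversal but $V_1,\ldots,V_m$ do not, then for some $k\ge 1$ there are $k$ of the sets, including $V_1$, with total weight at most $k-1$. The lemma follows by applying this to a minimal subfamily with no independent transversal.

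If $V_1$ is empty, which is necessarily so when $m=1$, take $k=1$. Suppose that $V_1$ is not empty. Deleting edges preserves the assumption on the weights, so we may assume that deleting any edge creates an independent transversal of $V_1,\ldots,V_m$. A vertex $x\in V_1$ must have a neighbor $x'$ in an independent transversal of $V_2,\ldots,V_m$, say $x'\in V_2$. The sets $V_1,\ldots,V_m$ have an independent transversal $T$ in $\Gamma-xx'$, and $T$ contains both $x$ and $x'$.

Let $R=N(x)\cup N(x')$ and consider the $m-1$ sets
\[(V_1\cup V_2)\setminus R,\quad V_3\setminus R,\quad\ldots,\quad V_m\setminus R.\]
The set $T\setminus\{x,x'\}$ is an independent transversal of all of them but the first. There is no independent transversal of all of them, since adding $x$ or $x'$ to it would give one of $V_1,\ldots,V_m$. By induction, some $k$ of these sets, including the first, have total weight at most $k-1$. Since $R$ has weight at most one, the corresponding $k+1$ original sets have total weight at most $k$.
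\end{proof}

We are now ready to choose the replacement for $M_i$.

\begin{lemma}
\label{lm-replace}
There is an admissible matching $M$ such that the vertices that are missed by $M$ and lie in no exceptional piece form an independent set in $G$.
\end{lemma}

\begin{proof}
For each piece $K$ that is not exceptional, let $V_K$ be the set of the edges and vertices that send charge to $K$, each weighted by the amount it sends. These sets are disjoint, and each has weight at least one by Lemma~\ref{lm-charge}. Define a graph $\Gamma$ on their union as follows. Two edges are adjacent if they have the same end in $A$, two vertices are adjacent if they are joined by a conflict, and there are no other adjacencies.

Let $x$ and $x'$ be adjacent in $\Gamma$. If they are edges with a common end $a\in A$, then $N(x)\cup N(x')$ consists of at most $d_H(a)$ elements, each of weight $1/d_H(a)$. If they are vertices, then $N(x)\cup N(x')$ consists of at most four vertices, each of which is incident with a conflict and so has weight $1/4$. By Lemma~\ref{lm-transversal}, the sets $V_K$ have an independent transversal $T$.

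We select a vertex $v_K$ in each piece $K$. If $K$ is exceptional, $v_K$ is arbitrary. Otherwise, $v_K$ is the element of $T\cap V_K$ if this element is a vertex, and its end in $K$ if it is an edge. The edges in $T$ have distinct ends in $A$. Together with a perfect matching of $H[C]$ and perfect matchings of all the graphs $K-v_K$, they form a matching of $H$. Let $M$ be a maximum matching of $H$ that covers all the vertices covered by this matching.

Being maximum, $M$ also covers $A$. So every vertex missed by $M$ belongs to $T$ or to an exceptional piece. All such vertices lie in $U$, and hence $M$ is admissible. If two vertices of $T$ missed by $M$ were adjacent in $G$, they would be joined by a conflict, contrary to the independence of $T$ in $\Gamma$.
\end{proof}

Start with any optimal packing and, for $i=1,2,3,4$ in turn, replace $M_i$ with the matching given by Lemma~\ref{lm-replace} for the current packing. The packing remains optimal, and replacing $M_i$ does not change $X_j$ for $j\ne i$. There are no exceptional pieces when $i\le 3$, so $X_1$, $X_2$ and $X_3$ are independent in the final packing.

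Consider the exceptional pieces of the last step that contain a vertex of the final set $X_4$. By Theorem~\ref{thm-GE}, all other vertices of such a piece are matched inside it, so the edge of $H_4$ leaving it is free. These pieces are therefore vertex-disjoint pendant balloons, and the vertices of $X_4$ outside them form an independent set. Hence the final packing is good, and Lemma~\ref{lm-good} completes the proof of Theorem~\ref{thm-main}.

\end{document}
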